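# Carleson estimates for $\bar\partial$ on arbitrary convex domains, and a smooth convex domain without sup-norm estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexandre proved $W^\alpha$ estimates for $\bar\partial$ on smooth convex domains of finite type. We prove them on every bounded convex domain in $\mathbb C^n$, with no smoothness or type hypothesis, for $0\le\alpha<1/(2n-3)$. In $\mathbb C^2$ this range is sharp. In finite type the same operator covers all $\alpha\in[0,1]$, with a weaker condition on the weight. We also prove $L^p$ estimates, $1\le p\le2$, on all bounded convex domains. Finally, for each $n\ge3$ we construct a smoothly bounded convex domain on which the sup-norm estimate fails, as do the $L^p$ estimates for large $p$ and the $W^\alpha$ estimates for $\alpha$ near $1$.

## 1. Introduction

### 1.1 Notation

Let $D\subset\mathbb C^n$, $n\ge2$, be a bounded convex domain containing $0$, and let $\sigma$ be surface measure on $bD$. Let $1-\delta$ be the Minkowski functional of $D$. Then $\delta$ is concave and comparable to the distance to $bD$. For $0\le t\le1$ write $z^t=(1-t)z$, so that $\delta(z^t)=t+(1-t)\delta(z)$.

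For $z\in D$ put
$$B_z=\{v:\ z+\lambda v\in D\text{ for all }\lambda\in\mathbb C,\ |\lambda|\le1\}.$$
This is the unit ball of a norm $\|\cdot\|_z$. Let $V_z=|B_z|$ be its volume. For a $(0,q)$-covector put $|\omega|_z=\sup_{v_i\in B_z}|\omega(\bar v_1,\dots,\bar v_q)|$. A form with measure coefficients can be written $f=\omega\,m$ with $m\ge0$, and we set $|f|_*=|\omega(z)|_z\,m$. Functions are identified with measures by means of Lebesgue measure $dV$.

The tent of $a\in D$ is
$$\mathcal T(a)=\{z\in D:\ \|z^t-a\|_a<\tfrac12\text{ for some }t\in[0,1]\}.$$
For positive measures put
$$\|\mu\|_{W^0}=\mu(D),\qquad \|\mu\|_{W^1}=\sup_{a\in D}\frac{\delta(a)}{V_a}\,\mu(\mathcal T(a)),$$
$$\|\mu\|_{W^\alpha}=\inf\{\|\mu_0\|_{W^0}^{1-\alpha}\|\mu_1\|_{W^1}^{\alpha}:\ \mu\le\mu_0^{1-\alpha}\mu_1^\alpha\},\qquad 0<\alpha<1 .$$
The last formula is the Amar–Bonami description [AB] of the interpolation space.

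For a $\bar\partial$-closed $(0,q)$-form $f$ we seek a solution of $\bar\partial u=f$ with
$$\|\delta^s|u|_*\|_{W^\alpha}\le C\|\delta^s|f|_*\|_{W^\alpha},\tag{I}$$
and, when $q=1$ and $p=1/(1-\alpha)<\infty$, with
$$\|u^b\|_{L^p(bD)}\le C\|\delta^{-1}|f|_*\|_{W^\alpha}.\tag{II}$$
The trace $u^b$ is defined by $\varepsilon^{-1}\int_0^\varepsilon\int_{bD}|u(\xi^t)-u^b(\xi)|\,d\sigma\,dt\to0$ as $\varepsilon\to0$.

In finite type these are the norms of [A]. Indeed, for $a=\xi^t$ with $\xi\in bD$ we have $D\cap(\xi+\frac12B_a)\subset\mathcal T(a)\subset\xi+CB_a$. The set $\xi+B_a$ is comparable to McNeal's polydisc $\mathcal P_t(\xi)$, which meets $bD$ in area $\approx V_a/t$. The vector norm in [A] is comparable to $\delta(z)\|v\|_z$. So the norm $\|f\|_{W^\alpha_{0,q}}$ of [A] is equivalent to $\|\delta^{-q}|f|_*\|_{W^\alpha}$.

### 1.2 Previous results

On strictly pseudoconvex domains, (II) is due to Amar and Bonami [AB] and (I) to Andersson and Carlsson [AC].

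Let $D$ be smooth, convex and of finite type, with multitype $(m_1(\xi),\dots,m_n(\xi))$ at $\xi\in bD$. Alexandre's main theorem [A, Theorem 2.8] is (I) for $0\le\alpha\le1$ and
$$s>-1-\sum_{i=n-q+2}^n\frac1{\max_\xi m_i(\xi)},$$
with an operator that depends on an upper bound for $s$. His Theorem 2.10 gives (II) and a BMO endpoint. Charpentier and Dupain [CD] extended the latter theorem to lineally convex domains of finite type, and proved weighted $L^p$ estimates there.

Less was known without finite type. In $\mathbb C^2$, Polking [P] proved $L^p$ estimates, $1<p<\infty$, on smooth convex domains, and Khanh and Raich [KR] proved boundary estimates under a quantitative restriction on flatness. In $\mathbb C^n$, the estimates of Tugores [T] and Jouenne [J] require a $C^3$ boundary and additional weights.

Sup-norm estimates hold on convex domains of finite type [DFF]. They can fail on smooth pseudoconvex domains [S, B], even of finite type [Du], and so can $L^p$ estimates [FS]. To my knowledge no convex counterexample was known.

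### 1.3 New results

Call $\kappa\ge0$ *$k$-admissible* if
$$|\omega|_z\le C\big(\delta(z)/\delta(z^t)\big)^\kappa|\omega|_{z^t}$$
for all $z\in D$, $t\in[0,1]$ and $(0,k)$-covectors $\omega$. The value $\kappa=0$ is always admissible, by (2) and (3) below.

**Theorem A.** *On every bounded convex domain there is a linear operator $T$ with the following properties. It is defined on all $(0,q)$-forms $f$, $1\le q\le n$, with measure coefficients such that $\delta^M|f|_*$ is finite for some $M$. It satisfies $\bar\partial Tf=f$ whenever $\bar\partial f=0$.*

1. *Let $0\le\alpha<1/(2n-3)$. Then $u=Tf$ satisfies* (II), *and satisfies* (I) *for all $s>-1$. More generally,* (I) *holds for $s>-1-\kappa$ if $\kappa$ is $(q-1)$-admissible.*
2. *If some positive number is $1$-admissible, the same conclusions hold for $0\le\alpha\le1$ in* (I) *and for $0\le\alpha<1$ in* (II).
3. *If $D$ is smooth and of finite type, then* (I) *holds for $0\le\alpha\le1$ and*
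$$s>-1-\min_{\xi\in bD}\sum_{i=n-q+2}^n\frac1{m_i(\xi)}.$$

Part 3 contains Alexandre's estimate, with one operator for all $s$. Its range of $s$ is strictly larger unless the relevant $m_i$ attain their maxima at a common point.

**Theorem B.** *Let $D$ be any bounded convex domain and let $1\le p\le2$. For every closed $(0,q)$-form $f$ with $|f|_*\in L^p(D)$ there is a solution of $\bar\partial u=f$ with $\||u|_*\|_{L^p}\le C_n\||f|_*\|_{L^p}$. In particular, for $q=1$ and Euclidean norms,*
$$\|u\|_{L^p(D)}\le C_n\operatorname{diam}(D)\,\|f\|_{L^p(D)}.$$

**Theorem C.** *Let $n\ge3$ and $p_n=4+4/(n-2)$. There is a bounded convex domain $D\subset\mathbb C^n$ with $C^\infty$ boundary, strongly convex except along one circle, with the following properties.*

1. *There is a closed $(0,1)$-form $f\in C(\overline D)\cap C^\infty(D)$, with $\delta^{-1}|f|_*\in W^1$, such that $\bar\partial u=f$ has no bounded solution. Nor has it a solution with trace in $L^p(bD)$ for any $p>p_n$.*
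2. *For each $p\in(p_n,\infty)$, some closed $(0,1)$-form in $L^p(D)$ has no solution in $L^p(D)$.*
3. *For $q=1$, $s>-1$ and $1-1/p_n<\alpha\le1$, no choice of solutions satisfies* (I).

*There is also a smoothly bounded convex domain in $\mathbb C^2$ on which* (I) *fails for $q=1$, $\alpha=1$ and every $s>-1$.*

For $n\ge3$ we do not determine the exact thresholds for $\alpha$ and $p$. We do not treat the BMO endpoint of [A], smoothness of $Tf$ up to the boundary, or sup-norm estimates in $\mathbb C^2$.

## 2. Geometry

Put $R(x,y)=1+\|y-x\|_x$, which is not symmetric. Set $B_x=\{0\}$ for $x\in bD$. Convexity gives
$$(1-\theta)\overline B_x+\theta \overline B_y\subset \overline B_{(1-\theta)x+\theta y}.\tag1$$
Let $x,y\in D$ be distinct and $r=\|y-x\|_x$. The points $x\pm(y-x)/r$ lie in $\overline D$. So (1) and the concavity of $\delta$ give
$$(1-r)_+B_x\subset B_y\subset(1+r)B_x,\qquad(1-r)\delta(x)\le\delta(y)\le(1+r)\delta(x).\tag2$$
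Also $(1-t)B_x\subset B_{x^t}$ and $\delta(x)B_0\subset B_x$, by (1). Hence
$$R(x,z)\le R(x,y)R(y,z),\qquad\|y^t-x^t\|_{x^t}\le\|y-x\|_x,\qquad\|v\|_x\lesssim|v|/\delta(x).\tag3$$
We use (2) and (3) constantly.

For $X\subset D$ let $X^*=\bigcup_{\eta\in X}(\eta+\frac18B_\eta)$. If $x\in\eta+\frac18B_\eta$, then $\eta\in x+\frac14B_x$ and $V_x\approx V_\eta$. By Fubini's theorem, every positive measure $m$ therefore satisfies
$$m(X)\lesssim\int_{X^*}\frac{m(x+\frac14B_x)}{V_x}\,dV(x).\tag4$$

If $B,B'$ are unit balls of complex norms and $v\in B$, then
$$|(x+B)\cap(x'+B')|\lesssim|B|\,(1+\|v\|_{B'})^{-2}.\tag5$$
To see this, slice by the lines $\lambda\mapsto y+\lambda v$. Such a line meets $x'+B'$ in a set of $\lambda$-diameter at most $2/\|v\|_{B'}$. If it meets $x+B$, then it meets $x+2B$ in a set containing a unit disc. This proves (5). Taking $B=R(\zeta,y)B_\zeta\supset B'=B_y$ and $v=\zeta-y$ gives
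$$V_y\lesssim R(\zeta,y)^{2n}R(y,\zeta)^{-2}V_\zeta.\tag6$$

The next lemma replaces the finite type hypothesis. It gains two powers of $L$ over the trivial bound.

**Lemma 1.** *Let $0<\tau\le\delta(y)$ and $M,L\ge1$. The set*
$$X=\{\eta\in D:\ \delta(\eta)\le6\tau,\ R(\eta,y)\le M,\ R(y,\eta)\le L\}$$
*has volume $\lesssim M^3L^{2n-2}V_y$.*

*Proof.* For each $\eta\in X$, some coordinate vector $e$ satisfies $\|e\|_\eta\ge c/\tau$, because $\eta$ is within $O(\tau)$ of $bD$. It suffices to treat the subset $X_e$ corresponding to one $e$.

Fix a complex line parallel to $e$, and let $\Omega$ be its intersection with $D$. Each $\eta\in X_e\cap\Omega$ is within $C\tau$ of $b\Omega$. So there is a unit vector $\mathbf n(\eta)\in\mathbb Ce$ such that $\langle\mathbf n(\eta),x-\eta\rangle_{\mathbb R}\le C\tau$ for all $x\in\Omega$.

Let $\eta_1,\eta_2\in X_e\cap\Omega$. Then $(\eta_1-y)/M\in B_{\eta_1}$ and $(y-\eta_2)/M\in B_{\eta_2}$. By (1), $\Omega$ contains the disc of radius $|\eta_1-\eta_2|/(2M)$ about their midpoint. Apply the two supporting inequalities to this disc and add them:
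$$|\eta_1-\eta_2|\Big(\frac1M-\frac{|\mathbf n(\eta_1)-\mathbf n(\eta_2)|}2\Big)\le2C\tau.$$
Divide the unit circle into $O(M)$ arcs of length at most $1/M$. The points whose normals lie in one arc form a set of diameter $O(M\tau)$. Thus $X_e\cap\Omega$ has area $O(M^3\tau^2)$.

Since $c\tau e\in B_y$, the projection of $B_y$ along $\mathbb Ce$ has volume $O(V_y/\tau^2)$. The projection of $X_e$ therefore has volume $O(L^{2n-2}V_y/\tau^2)$. ∎

**Lemma 2.** *If $\|\nu\|_{W^1}\le1$, $0<\tau\le\delta(y)$ and $b>2n-4$, then*
$$\int_{\delta(\zeta)\le4\tau}R(\zeta^\tau,y)^{-4}R(y,\zeta)^{-b-2}\,d\nu(\zeta)\lesssim V_y/\tau.$$

*Proof.* Let $m$ be the image of $\nu|_{\{\delta\le4\tau\}}$ under $\zeta\mapsto\zeta^\tau$. It is carried by $\{\tau\le\delta\le5\tau\}$, and $m(x+\frac14B_x)\le\nu(\mathcal T(x))\le V_x/\delta(x)$. By (4) and Lemma 1,
$$m\{\eta:R(\eta,y)\le M,\ R(y,\eta)\le L\}\lesssim M^3L^{2n-2}V_y/\tau.$$
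Now use $R(y,\zeta^\tau)\lesssim R(y,\zeta)$ and sum over dyadic $M$ and $L$. ∎

We also need to integrate powers of $\delta$. Fix $\zeta\in D$, put $t=\delta(\zeta)$, and let $Y\subset\{z\in\overline D:R(\zeta,z)\le M\}$. Let $\pi$ be radial projection onto $bD$, and put
$$\widetilde Y=\{\xi^u:\ \xi\in\pi Y,\ t/4\le u\le t/2\}.$$
If $z\in Y$ and $y=\pi(z)^u\in\widetilde Y$, then
$$|y-z|\lesssim\delta(z)+t\lesssim Mt,\qquad R(\zeta,y)\lesssim M,\qquad R(z^t,y)\lesssim M.\tag7$$
In the coordinates $z=\xi^u$ we have $dV\approx(1-u)^{2n-1}du\,d\sigma(\xi)$. So, for $\beta>-1$,
$$t\,\sigma(\pi Y)\approx|\widetilde Y|\lesssim M^{2n}V_\zeta,\qquad\int_Y(\delta/t)^\beta dV\lesssim M^{1+\beta}|\widetilde Y|.\tag8$$

## 3. The operator

We use a Berndtsson–Andersson kernel. Its weight is built from $n$ supporting hyperplanes at each point, rather than from one support function. The constants in the kernel estimates depend only on $n$ and on the decay exponent $N$.

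**Local coordinates.** We use an affine normalization of a kind familiar from the study of invariant metrics (compare [NPZ]). Fix $a\in D$. The complex linear forms $L$ with $\operatorname{Re}L(z-a)\le1$ on $D$ form a compact set, and $\|v\|_a$ is the maximum of $|L(v)|$ over this set. Choose $L_{a,1},\dots,L_{a,n}$ in it with maximal $|\det|$. Cramer's rule gives
$$\max_j|L_{a,j}(v)|\le\|v\|_a\le n\max_j|L_{a,j}(v)|.$$
Put
$$F_a(v)=\prod_{j=1}^n\exp\Big(1-\sqrt{1+L_{a,j}(v)/2}\Big).$$
Let $\zeta\in a+\frac18B_a$, $z\in\overline D$ and $v\in[0,\zeta-z]$. Then each radicand has real part at least $7/16$. Hence the gradient of $F_a$ at $v$ is bounded in the coordinates $L_{a,j}$, and
$$|F_a(\zeta-z)|\lesssim e^{-c\sqrt{R(\zeta,z)}}.\tag9$$
The form $Q_a=\sum_i\big(\int_0^1\partial_iF_a(t(\zeta-z))\,dt\big)d\zeta_i$ is therefore holomorphic and bounded in these coordinates. It satisfies $1+\langle Q_a,\zeta-z\rangle=F_a(\zeta-z)$.

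**Patching.** Choose a maximal family of points $a_i$ for which the sets $a_i+\frac1{40}B_{a_i}$ are disjoint. By (2) and volume comparison, the sets $a_i+\frac1{16}B_{a_i}$ cover $D$, and the sets $a_i+\frac14B_{a_i}$ are locally finite with bounded overlap. So there is a smooth partition of unity $\chi_i\ge0$, supported in $a_i+\frac18B_{a_i}$, with $|\bar\partial\chi_i|_\zeta\lesssim1$. Define
$$Q=\sum_i\chi_i(\zeta)Q_{a_i},\qquad G=1+\langle Q,\zeta-z\rangle=\sum_i\chi_i(\zeta)F_{a_i}(\zeta-z),$$
$$S=\sum_{i,j}\chi_i(\zeta)\,\overline{L_{a_i,j}(\zeta-z)}\,L_{a_i,j}(d\zeta).$$
Then $\langle S,\zeta-z\rangle\approx\|\zeta-z\|_\zeta^2$.

The Berndtsson–Andersson formula [BA] applies to any smooth $Q$, and to any smooth $S$ that satisfies $|S|\lesssim|\zeta-z|$ and $|\langle S,\zeta-z\rangle|\gtrsim|\zeta-z|^2$ locally. It says that, for suitable constants $c_k$, the kernel
$$\mathsf K=\sum_{k=0}^{n-1}c_kG^{n-k}\frac{S\wedge(\bar\partial Q)^k\wedge(\bar\partial S)^{n-1-k}}{\langle S,\zeta-z\rangle^{n-k}}$$
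satisfies
$$\bar\partial\mathsf K=[\Delta]-c_n(\bar\partial Q)^n\quad\text{on }D\times D.\tag{10}$$
Here $\bar\partial$ acts in both variables, and $[\Delta]$ is the part of the diagonal current of degree $n$ in $d\zeta$.

Since $Q$ is holomorphic in $z$, the last term has degree $n$ in $d\bar\zeta$ and annihilates $(0,q)$-forms with $q\ge1$. Put $Tf(z)=\pm\int_Df(\zeta)\wedge\mathsf K(\zeta,z)$, with the sign determined by the degree. Then $f=\bar\partial Tf+T\bar\partial f$ for smooth compactly supported $f$. By regularization, this also holds for compactly supported $f$ such that $f$ and $\bar\partial f$ have measure coefficients.

**Size of the kernel.** Express both $d\zeta$ and $dz$ in the coordinates $L_{\zeta,j}$, frozen at $\zeta$. In these coordinates
$$S=O(\|z-\zeta\|_\zeta),\qquad \bar\partial S=O(R(\zeta,z)),\qquad \bar\partial Q=O(1),$$
and the volume form is comparable to $dV/V_\zeta$. Every term of $\mathsf K$ contains a factor $G$. So by (9), for every $N$, the integrand of $Tf(z)$ is bounded in the norm $|\cdot|_\zeta$ by $C_NP_N(\zeta,z)\,d|f|_*(\zeta)$, where
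$$P_N(\zeta,z)=V_\zeta^{-1}\,\|z-\zeta\|_\zeta^{1-2n}\,R(\zeta,z)^{-N}.$$

Let $\kappa$ be $(q-1)$-admissible and $t=\delta(\zeta)$. Since $R(\zeta,z^t)\lesssim R(\zeta,z)$, every $(0,q-1)$-covector satisfies
$$|\omega|_z\lesssim(\delta(z)/t)^\kappa R(\zeta,z)^{q-1}|\omega|_\zeta,$$
with a constant that now depends on $D$. Thus, for every $N$,
$$|Tf(z)|_z\lesssim\int_D\Big(\frac{\delta(z)}{\delta(\zeta)}\Big)^\kappa P_N(\zeta,z)\,d|f|_*(\zeta).\tag{11}$$

**The equation.** We have $R(\zeta,z)\ge\delta(z)/\delta(\zeta)$ and $V_\zeta\gtrsim\delta(\zeta)^{2n}$. So, for $z$ in a compact set, the kernel vanishes to infinite order as $\zeta\to bD$. Hence $Tf\in L^1_{\rm loc}$ whenever some $\delta^M|f|_*$ is finite.

Suppose also that $\bar\partial f=0$, and let $\theta_J=\sum_{i\le J}\chi_i$. Then
$$\theta_Jf=\bar\partial T(\theta_Jf)+T(\bar\partial\theta_J\wedge f).$$
The functions $|\bar\partial\theta_J|_\zeta$ are uniformly bounded and eventually vanish on each compact set. Dominated convergence gives $\bar\partial Tf=f$.

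## 4. Proof of Theorem A

### 4.1 The interior estimate

For $\beta>-1$ define
$$\mathcal A\mu(z)=\int_D(\delta(z)/\delta(\zeta))^\beta P_N(\zeta,z)\,d\mu(\zeta).$$
By (11), with $\beta=s+\kappa$, the assertions about (I) in parts 1 and 2 follow from the next proposition.

**Proposition 3.** *For $N$ large, $\mathcal A$ is bounded on $W^\alpha$ for $0\le\alpha<1/(2n-3)$. If some positive number is $1$-admissible, it is bounded for $0\le\alpha\le1$.*

*Proof.* Put $E(\zeta,z)=R(z^{\delta(\zeta)},\zeta)$. Let $\mathcal A_b$ be the operator obtained by multiplying the kernel of $\mathcal A$ by $E^{-b}$.

Call $\{z:\|z-\zeta\|_\zeta<\frac12\}$ the singular region. There $E\approx1$ and $\delta(z)\approx\delta(\zeta)$, so the integral of the kernel over it is $O(1)$. Outside it, $P_N\lesssim V_\zeta^{-1}R(\zeta,z)^{-N}$.

*Step 1: $\mathcal A_b$ is bounded on $W^0$ for $b>-1$.*

Fix $\zeta$, and let $Y=\{z\in D:R(\zeta,z)\le M,\ E(\zeta,z)\ge L\}$. By (7), $\widetilde Y$ lies in the convex set $\Omega=D\cap(\zeta+CMB_\zeta)$, and $R(y,\zeta)\gtrsim L/M$ for $y\in\widetilde Y$.

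If $y\in\theta\zeta+(1-\theta)\Omega$ with $0<\theta<1$, then $B_y\supset\theta B_\zeta$, so $R(y,\zeta)\lesssim M/\theta$. Thus $\widetilde Y$ misses this homothetic copy of $\Omega$ when $\theta=C'M^2/L<1$. In all cases,
$$|\widetilde Y|\lesssim M^2L^{-1}|\Omega|\lesssim M^{2n+2}L^{-1}V_\zeta.$$
Use (8) and sum over dyadic $M$ and $L$. This shows that the $z$-integral of the kernel of $\mathcal A_b$ is bounded uniformly in $\zeta$.

*Step 2: $\mathcal A_b$ is bounded on $W^1$ for $b>2n-4$.*

Let $\|\nu\|_{W^1}\le1$ and $a\in D$. For $z\in\mathcal T(a)$, choose $u$ with $z^u\in a+\frac12B_a$. Then $u\le\frac32\delta(a)$, and (2), (3) give
$$\delta(z)\le\tfrac32\delta(a),\qquad R(a,z)\lesssim1,\qquad R(z^{\delta(a)},a)\lesssim1.\tag{12}$$

First consider the part of $\nu$ where $\tau<\delta(\zeta)\le2\tau$, with $\tau=2^j\delta(a)<1$ and $j\ge2$. A point $z\in\mathcal T(a)$ is then outside the singular region. With $y=z^\tau$ we have
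$$R(\zeta,y)+R(\zeta^\tau,y)\lesssim R(\zeta,z),\qquad R(y,\zeta)\lesssim E(\zeta,z).$$
By (6),
$$P_NE^{-b}\lesssim V_y^{-1}R(\zeta^\tau,y)^{-4}R(y,\zeta)^{-b-2}.$$
By Lemma 2, this part of $\nu$ contributes $O(\delta(z)^\beta\tau^{-1-\beta})$ to $\mathcal A_b\nu(z)$. By (8) and (12), $\int_{\mathcal T(a)}\delta^\beta dV\lesssim\delta(a)^\beta V_a$. Integrating over $\mathcal T(a)$ and summing in $j$ gives $O(V_a/\delta(a))$.

Now let $\tau=\delta(a)$ and $\delta(\zeta)\le4\tau$. For $z\in\mathcal T(a)$, (3) and (12) give
$$R(\zeta^\tau,a)\lesssim R(\zeta,z),\qquad R(a,\zeta)\lesssim E(\zeta,z).\tag{13}$$
Let $Y=\{z\in\mathcal T(a):R(\zeta,z)\le M\}$. By (7), $\widetilde Y\subset(\zeta+CMB_\zeta)\cap(a+CB_a)$. If $z\in Y$, then $v=z-\zeta$ lies in $MB_\zeta$, and $1+\|v\|_a\gtrsim R(a,\zeta)$. So (5) gives
$$|\widetilde Y|\lesssim M^{2n}V_\zeta R(a,\zeta)^{-2}.$$
By (8) and (13), the integral over $\mathcal T(a)$ of the kernel of $\mathcal A_b$ is
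$$\lesssim R(\zeta^\tau,a)^{-4}R(a,\zeta)^{-b-2}.$$
This bound also covers the singular region: if that region meets $\mathcal T(a)$, both factors are $\approx1$ by (13). Lemma 2 with $y=a$ now gives $O(V_a/\delta(a))$.

*Step 3: intermediate $\alpha$.*

If $\alpha<1/(2n-3)$, we can choose $b_0>-1$ and $b_1>2n-4$ with $(1-\alpha)b_0+\alpha b_1=0$. If $\mu\le\mu_0^{1-\alpha}\mu_1^\alpha$, Hölder's inequality gives
$$\mathcal A\mu\le(\mathcal A_{b_0}\mu_0)^{1-\alpha}(\mathcal A_{b_1}\mu_1)^\alpha.$$
This proves the first assertion.

Suppose that $\kappa>0$ is $1$-admissible, and let $t=\delta(\zeta)$. By duality, $\|v\|_{\zeta^u}\lesssim(t/u)^\kappa\|v\|_\zeta$. Take $u=\min(1,CR(\zeta,z)^{1/\kappa}t)$ with $C$ large. Then $\|z^u-\zeta^u\|_{\zeta^u}\le\frac12$, so
$$E(\zeta,z)\le R(z^t,z^u)R(z^u,\zeta^u)R(\zeta^u,\zeta)\lesssim u/t\lesssim R(\zeta,z)^{1/\kappa}.$$
After increasing $N$, Step 2 applies to $\mathcal A$ itself. Hölder's inequality gives the remaining $\alpha$. ∎

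### 4.2 The boundary estimate

Let $q=1$ and $\mu=\delta^{-1}|f|_*$. Define $u^b(\xi)$ by the integral for $Tf$ with $z=\xi\in bD$. Since $\|\xi-\zeta\|_\zeta\ge1$, for every $N$ we have
$$|u^b(\xi)|\lesssim\int_D\frac{\delta(\zeta)}{V_\zeta}R(\zeta,\xi)^{-N}d\mu(\zeta).\tag{14}$$
By (8), $\|u^b\|_{L^1}\lesssim\mu(D)$. Also by (8),
$$\varepsilon^{-1}\int_{\delta<\varepsilon}P_N(\zeta,z)\,dV(z)\lesssim1/\delta(\zeta).$$
For $\varepsilon\ge\delta(\zeta)/2$ this follows from $\int P_N\,dV\lesssim1$, and otherwise from the bound on $\sigma(\pi Y)$. Hence $\varepsilon^{-1}\int_{\delta<\varepsilon}|Tf|\,dV\lesssim\mu(D)$.

For compactly supported $f$, closed or not, $u^b$ is the trace of $Tf$ by continuity of the kernel. The two bounds just proved extend this to all finite $\mu$. This proves (II) for $\alpha=0$.

Let $0<\alpha<1$ be in the range of Proposition 3, and put $F(y)=\int V_\zeta^{-1}R(\zeta,y)^{-N}d\mu(\zeta)$. For large $N$, $\|F\|_{W^\alpha}\lesssim\|\mu\|_{W^\alpha}$. Since $R(\zeta,\xi^t)\lesssim R(\zeta,\xi)$ for $t\le\delta(\zeta)$, (14) gives $|u^b(\xi)|\lesssim\int_0^1F(\xi^t)\,dt$.

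Let $I(a)$ be the set of $\xi\in bD$ such that $[0,\xi]$ meets $a+\frac18B_a$. If $\xi^t\in a+\frac18B_a$, then $F(\xi^t)\approx F(a)$ and $t\le2\delta(a)$. For fixed $\xi^t$, these points $a$ fill a set of volume $\approx V_{\xi^t}$. Averaging over them, we obtain for $h\ge0$
$$\int_{bD}h|u^b|\,d\sigma\lesssim\int_D\hat hF\,dV,\qquad\hat h(a)=\frac{\delta(a)}{V_a}\int_{I(a)}h\,d\sigma.$$
By Hölder's inequality and duality, it suffices to show that $h\mapsto\hat h$ is bounded from $L^{1/\alpha}(\sigma)$ to $L^{1/\alpha}(\nu)$ when $\|\nu\|_{W^1}\le1$. It is bounded on $L^\infty$ by (8). By the Marcinkiewicz theorem, only weak type $(1,1)$ remains.

Suppose that $I(a)\cap I(a')\ne\emptyset$ and $\delta(a')\le2\delta(a)$, and put $\tau=\min(1,3\delta(a))$. We claim that $a'\in\mathcal T(a^\tau)$. This is clear if $\tau=1$. Otherwise choose $y\in a+\frac18B_a$ and $y'\in a'+\frac18B_{a'}$ on one ray. Since $\delta(y')\le\tau$, we have $y^\tau=(y')^u$ for some $u$. By (2) and (3),
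$$\|(a')^u-a^\tau\|_{a^\tau}\le\tfrac18+\tfrac98\cdot\tfrac17<\tfrac12,$$
which proves the claim. Moreover $\nu(\mathcal T(a^\tau))\lesssim V_a/\delta(a)$, because $R(a,a^\tau)\lesssim1$.

Vitali's selection, by dyadic size of $\delta$, now gives points $a_i\in\{\hat h>\lambda\}$ with disjoint sets $I(a_i)$ such that
$$\nu\{\hat h>\lambda\}\lesssim\sum_iV_{a_i}/\delta(a_i)\le\lambda^{-1}\|h\|_{L^1}.$$
This proves (II).

### 4.3 Finite type

For part 3 it suffices to show that $\min_\xi\sum_{i>n-k}1/m_i(\xi)$ is $k$-admissible. This number is positive for $k=1$, so part 2 then applies.

Fix $\xi_0\in bD$ and write $m_i=m_i(\xi_0)$. By the definition of the multitype in [A], there is an $i$-dimensional subspace $H_i$ such that each complex line through $\xi_0$ with direction in $H_i$ has order of contact at most $m_i$ with $bD$.

For $\xi\in bD$ near $\xi_0$ and a unit vector $v\in H_i$, put $w(\rho)=\max_{|\lambda|\le\rho}(-\delta(\xi+\lambda v))$. By convexity this is also the maximum of $|\delta(\xi+\lambda v)|$. Let $C_j$ be the sum of the moduli of the Taylor coefficients of order $j$ of $\lambda\mapsto\delta(\xi+\lambda v)$. By compactness, $\sum_{j\le m_i}C_j\gtrsim1$. So, uniformly for small $\rho$,
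$$w(\rho)\approx\sum_{1\le j\le m_i}C_j\rho^j.$$
In particular $w(\rho')/w(\rho)\lesssim(\rho'/\rho)^{m_i}$ for small $\rho\le\rho'$.

By homogeneity, $\rho=((1-t)\|v\|_{\xi^t})^{-1}$ solves $w(\rho)=t/(1-t)$. Hence
$$\|v\|_{\xi^{t'}}\lesssim(t/t')^{1/m_i}\|v\|_{\xi^t},\qquad v\in H_i,\quad t\le t'.$$
This holds first for small $t'$, and then for all $t'\le1$, since the norms are uniformly equivalent on compact subsets of $D$.

Replace the two norms by comparable Hermitian norms. By the min–max principle, the $i$-th smallest singular value of the identity map from $\|\cdot\|_{\xi^t}$ to $\|\cdot\|_{\xi^{t'}}$ is $O((t/t')^{1/m_i})$. The norm of the induced map on $k$-covectors is the product of the $k$ largest singular values. A finite cover of $bD$ completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

All constants in this section depend only on $n$.

**Local smoothing.** Let $\vartheta$ be a smooth function of $\langle S,\zeta-z\rangle$ that equals $1$ near the diagonal and is supported in $\|z-\zeta\|_\zeta<\frac18$. Let $T_0$ be the operator with kernel $\vartheta\mathsf K$. By (10), $f=\bar\partial T_0f+f_1$, where $f_1$ is closed and is obtained from the kernel $\pm\bar\partial\vartheta\wedge\mathsf K$.

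Schur's test gives $\||T_0f|_*\|_p\lesssim\||f|_*\|_p$. The kernel of $f_1$ is $O(1/V_\zeta)$, so
$$\gamma_i:=\sup_{a_i+\frac1{16}B_{a_i}}|f_1|_*^p\lesssim\frac1{V_{a_i}}\int_{a_i+\frac14B_{a_i}}|f|_*^p\,dV.$$

**A weight adapted to $f$.** We may assume $f_1\neq0$. Put $M(z)=\sum_i\gamma_i|F_{a_i}(a_i-z)|^2$. By (9) and bounded overlap, $\int M\lesssim\int|f|_*^p$. Also $M\gtrsim|f_1|_*^p$. The function $\psi=\frac{2-p}p\log M$ is smooth and plurisubharmonic, and
$$\int|f_1|_*^2e^{-\psi}dV\lesssim\int M\,dV.$$

**An $L^2$ estimate.** We use the Donnelly–Fefferman argument in the form of [BC]. Let $\mathcal K$ be the Bergman kernel and $\varphi=\log\mathcal K(z,z)$. The Bergman metric $i\partial\bar\partial\varphi$ is comparable to $\|\cdot\|_z^2$, with constants depending only on $n$ [NPZ].

We have $\mathcal K(z,z)\approx1/V_z$. The upper bound is the mean value inequality on $z+B_z$, and the lower bound follows by testing with $F_z(z-\cdot)$. Thus $|\mathcal K(x,z)|\lesssim\mathcal K(z,z)$ for $x\in z+\frac12B_z$, and Cauchy's estimate gives $|\bar\partial\varphi|_z\lesssim1$.

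Measure forms in the Bergman metric, and work on $\rho D$ with $\rho<1$. Apply the Hörmander–Demailly theorem [De] to the $(n,q)$-forms $dz_1\wedge\dots\wedge dz_n\wedge g$. It says that if $i\partial\bar\partial\Psi\ge c\,i\partial\bar\partial\varphi$, then each closed $g$ has a solution $v$ with $\int|v|^2e^{-\Psi}dV\le c^{-1}\int|g|^2e^{-\Psi}dV$.

Let $u_1$ be the minimal solution of $\bar\partial u_1=f_1$ for the weight $\psi+\varepsilon\varphi$. Then $u_1e^{\varepsilon\varphi}$ is orthogonal to closed forms for the weight $\psi+2\varepsilon\varphi$. Therefore
$$\int_{\rho D}|u_1|^2e^{-\psi}\le\frac1{2\varepsilon}\int_{\rho D}|f_1+\varepsilon\bar\partial\varphi\wedge u_1|^2e^{-\psi}.$$
For small $\varepsilon$, the term in $u_1$ on the right can be absorbed. A weak limit as $\rho\to1$ gives a solution on $D$ with $\int|u_1|_*^2e^{-\psi}\lesssim\int M$. By Hölder's inequality,
$$\int|u_1|_*^p\le\Big(\int|u_1|_*^2e^{-\psi}\Big)^{p/2}\Big(\int M\Big)^{1-p/2}\lesssim\int|f|_*^p.$$
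Take $u=T_0f+u_1$. ∎

## 6. Proof of Theorem C

We first disprove a weighted estimate for certain convex weights, and then build these weights into a Hartogs domain. The passage from weights to Hartogs domains follows [FS, B].

### 6.1 The weights

Put $k=n-2$ and write $x=(z,\lambda)\in\mathbb C^k\times\mathbb C$. A dot denotes the bilinear product. For $a\in\mathbb C^k$ and large $K$ put
$$\ell_a(x)=2\bar a\cdot z+\lambda\,\bar a\cdot\bar a-|a|^2,\qquad\phi_K=\max_{|a|\le2K}\operatorname{Re}\ell_a.$$
The function $\phi_K$ is convex and nonnegative, and $\phi_K(0)=0$. Translating its argument by $(z,\lambda)$ changes it by at most $4K|z|+4K^2|\lambda|$.

At the point $(a-\lambda\bar a,\lambda)$, direct computation gives
$$\ell_b-\ell_a=\lambda(\bar b-\bar a)\cdot(\bar b-\bar a)-|b-a|^2+2i\operatorname{Im}(\bar b\cdot a).\tag{15}$$
Hence $\phi_K=\operatorname{Re}\ell_a$ at this point whenever $|\lambda|\le1$ and $|a|\le2K$.

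The boundaries of these analytic discs overlap heavily. If $\lambda=e^{2i\theta}$ and $a=e^{i\theta}(\xi+i\eta)$ with $\xi,\eta\in\mathbb R^k$, then
$$(a-\lambda\bar a,\lambda)=X(\theta,\eta):=(2ie^{i\theta}\eta,e^{2i\theta}),$$
which does not depend on $\xi$. Let $\Sigma=\{X(\theta,\eta):0\le\theta\le\pi,\ |\eta|\le K\}$, with the measure $d\theta\,d\eta$. Its total mass is $\approx K^k$.

**Lemma 4.** *There is a smooth closed form $g_K$ on $\mathbb C^{k+1}$, a multiple of $d\bar\lambda$ supported in $|\lambda|<\frac12$, with $|g_K|\lesssim e^{\phi_K}$ and the following property. Every solution of $\bar\partial v=g_K$ on $\{|z|<3K,\ |\lambda|<2\}$ satisfies*
$$\int_\Sigma|ve^{-\phi_K}|^2\gtrsim K^{2k}.$$
*The constants do not depend on $K$.*

*Proof.* Let $\Gamma=\{b\in\mathbb Z[i]^k:|b|\le K-1\}$. Fix a smooth radial function $\chi$ supported in $|\lambda|<\frac12$, with integral $\pi$. For signs $\epsilon_b$ to be chosen, put
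$$h=\sum_{b\in\Gamma}\epsilon_be^{\ell_b},\qquad g_K=h\,\chi(\lambda)\,d\bar\lambda.$$
This form is closed. For $|\lambda|\le\frac12$, the function $a\mapsto\operatorname{Re}\ell_a(x)+\frac12|a|^2$ is concave. So if $a_*$ realizes $\phi_K(x)$, then $\operatorname{Re}\ell_b(x)\le\phi_K(x)-\frac12|b-a_*|^2$. Summing over $b$ gives $|g_K|\lesssim e^{\phi_K}$.

Let $v$ be a solution; it is smooth. For $|a|\le K$ put $U_a(\lambda)=(ve^{-\ell_a})(a-\lambda\bar a,\lambda)$. Stokes' theorem, the mean value property and (15) give
$$\frac1\pi\int_0^\pi U_a(e^{2i\theta})e^{2i\theta}d\theta=h(a,0)e^{-|a|^2}=\sum_b\epsilon_be^{-|a-b|^2+2i\operatorname{Im}(\bar b\cdot a)}.\tag{16}$$
Multiply by
$$\Theta(a)=\sum_b\epsilon_b\mathbf 1_{\{|a-b|<1/2\}}e^{-2i\operatorname{Im}(\bar b\cdot a)}$$
and integrate in $a$. Let $I$ be the real part of the result. By the right side of (16), $I$ depends only on the signs.

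On the left side, substitute $a=e^{i\theta}(\xi+i\eta)$ and integrate first in $\xi$. This gives
$$\pi I\le\|ve^{-\phi_K}\|_{L^2(\Sigma)}\|J\|_{L^2(\Sigma)},\qquad J(\theta,\eta)=\int_{\mathbb R^k}\Theta(a)e^{-i\operatorname{Im}\ell_a(X(\theta,\eta))}d\xi.$$
The function $J$ also depends only on the signs.

Choose the signs independently and uniformly at random. Then $\mathbb EI\approx\#\Gamma\approx K^{2k}$. A real $k$-plane meets $O(K^k)$ of the balls $|a-b|<\frac12$. So $\mathbb E|J(\theta,\eta)|^2\lesssim K^k$, and $\mathbb E\|J\|^2\lesssim K^{2k}$.

For a small constant $c>0$, some choice of signs therefore satisfies $I\ge c(K^{2k}+\|J\|^2)$. Then $I>0$ and $I\ge2cK^k\|J\|$, which proves the lemma. ∎

### 6.2 The domain

For $j\ge j_0$, with $j_0$ large, put
$$K_j=2^{j!},\qquad r_j=K_{j-1}^{-4}=K_j^{-4/j},\qquad N_j=K_j^j,\qquad A_j(z,\lambda)=(3K_jz/r_j,\ 2\lambda/r_j).$$
The function $\phi_{K_j}\circ A_j$ is $K_j^3$-Lipschitz and vanishes at $0$. Let $\psi_j$ be the convolution of $(\phi_{K_j}\circ A_j-1)_+$ with a standard mollifier of radius $r_{j+1}=K_j^{-4}$. Then:

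- $\psi_j$ is smooth, convex and nonnegative, and vanishes for $|x|\le2r_{j+1}$;
- $|\psi_j-\phi_{K_j}\circ A_j|\le2$;
- on bounded sets, the derivatives of order $m$ of $\psi_j$ are $O_m(K_j^{3+4m})$.

Let $\Phi_0$ be smooth, radial and convex, equal to $\exp(-|x|^{-1/2})$ near $0$, with positive definite Hessian away from $0$. Define
$$\Phi=\Phi_0+\sum_{j\ge j_0}\frac{2\psi_j}{N_j},\qquad\rho(x,w)=1-|w|^2-\Phi(x),\qquad D=\{\rho>0\}\subset\mathbb C^{n-1}\times\mathbb C.$$
The series converges in $C^\infty$ on bounded sets. So $D$ is smooth, bounded and convex, and it is strongly convex off the circle $\{x=0,\ |w|=1\}$. On $D$ we have $\rho\approx\delta$.

Let $|x|\le2r_j$. Then $\psi_i(x)=0$ for $i<j$, while $\Phi_0$ and the terms with $i>j$ add up to $O(1/N_j)$. Thus $N_j\Phi/2=\psi_j+O(1)$, and $N_j\Phi^2\lesssim K_j^6/N_j\le1$. It follows that
$$|w|^{N_j}\approx e^{-\psi_j(x)}\qquad\text{if }|x|\le2r_j\text{ and }0\le\rho\le2/N_j.\tag{17}$$

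If $\zeta=(x,w)\in D$ and $(y,\omega)\in B_\zeta$, adding the inequalities $\rho(\zeta\pm(y,\omega))>0$ gives
$$\Phi(x+y)+\Phi(x-y)-2\Phi(x)\le2\rho(\zeta).\tag{18}$$
The same bound holds for each convex summand of $\Phi$. On bounded sets the Hessian of $\Phi_0$ is $\gtrsim\exp(-|x|^{-1/2})$. Also $|x+ty|\ge|y|/4$ outside a $t$-interval of length $\frac12$. So the left side of (18) is $\gtrsim|y|^2\exp(-2|y|^{-1/2})$. Consequently
$$|d\bar\lambda|_\zeta\lesssim\log^{-2}(2/\delta(\zeta)).\tag{19}$$

### 6.3 The forms

Let $f_j=r_jw^{N_j}A_j^*g_{K_j}$. This is a smooth closed form on $\mathbb C^n$, and a multiple of $d\bar\lambda$. On $D$ its Euclidean norm satisfies
$$|f_j|\lesssim|w|^{N_j}e^{\psi_j}\le e^{-N_j\rho/2}.$$
By (8) and (12), a measure of the form $\Psi(\delta)\,dV$ has $W^\alpha$ norm $\lesssim\int_0^1\Psi$ for every $\alpha\in[0,1]$. Using also (19), we get, for $s>-1$,
$$\|f_j\|_{L^p}\lesssim N_j^{-1/p},\qquad\|\delta^s|f_j|_*\|_{W^\alpha}\lesssim N_j^{-1-s},\qquad\|\delta^{-1}|f_j|_*\|_{W^1}\lesssim1.\tag{20}$$

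Write $K,N,r$ for $K_j,N_j,r_j$, and let $\bar\partial u=f_j$ on $D$. Then $u$ is smooth, and holomorphic in $w$. Its coefficient $u_N(x)$ of $w^N$ solves $\bar\partial u_N=rA_j^*g_K$. Put
$$F=|u_N|e^{-\psi_j},\qquad\Sigma_j=A_j^{-1}\Sigma,\qquad\Pi=A_j^{-1}\{|z|<K^{-1},\ |\lambda|<K^{-2}\}.$$
Give $\Sigma_j$ the measure $d\theta\,d\eta$. Lemma 4 and Hölder's inequality give, for $p\ge2$,
$$\sup_{\Sigma_j}F\gtrsim rK^{k/2},\qquad\int_{\Sigma_j}F^p\gtrsim r^pK^{k+kp/2}.\tag{21}$$

For $x\in\Sigma_j$, the function $u_N$ is holomorphic on $x+\Pi$, and $\psi_j$ has bounded oscillation there. Hence, for $p\ge1$,
$$F(x)^p\lesssim|\Pi|^{-1}\int_{x+\Pi}F^p\,dV.\tag{22}$$
A given point lies in $x+\Pi$ only for a set of $x\in\Sigma_j$ of measure $O(K^{-k-2})$. Also $|\Pi|\approx(r/K^2)^{2k+2}$. So (21) yields the following, for $p\geq2$ and any positive measure $m$ on $\mathbb C^{n-1}$:
$$\text{if }F(x)^p\lesssim\frac{m(x+\Pi)}{|\Pi|}\text{ on }\Sigma_j,\quad\text{then}\quad m(\mathbb C^{n-1})\gtrsim M_j:=r^{p+2k+2}K^{kp/2-2k-2}.\tag{23}$$
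The exponent of $K$ is positive exactly when $p>p_n$. In that case $M_j$ grows faster than any exponential in $j$, because $r=K^{-4/j}$.

**Parts 1 and 2.** The function $u_Nw^N$ is a Fourier component of $u$ for the rotations of $w$. Passing to this component commutes with traces, and does not increase $L^p$ norms on $D$ or on $bD$. For fixed $x$ with $|x|\le2r$, the annulus $\{w:1/N<\rho<2/N\}$ has area $\pi/N$. So (17) and (21)–(23) give
$$\|u\|_\infty\gtrsim rK^{k/2},\qquad\|u\|_{L^p(D)}^p\gtrsim M_j/N,\qquad\|u^b\|^p_{L^p(bD)}\gtrsim M_j.\tag{24}$$

Take $f=\sum_j c_jf_j$, with $c_j=2^{-j}$ for part 1 and $c_j=2^{-j}N_j^{1/p}$ for part 2. By (20), the first series converges uniformly on $\overline D$ and has $\delta^{-1}|f|_*\in W^1$, and the second converges in $L^p$. Both converge in $C^\infty(D)$. Indeed, on a compact subset $|w|\le c<1$, while each derivative of $A_j^*g_{K_j}$ is $O(e^{CK_j^3})$.

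If $\bar\partial u=f$, then the $w^{N_j}$ component of $u$, divided by $c_j$, solves the equation for $f_j$. Letting $j\to\infty$ in (24) proves parts 1 and 2.

**Part 3.** For $x\in\Sigma_j$ let
$$E_x=\{(x',w):\ x'\in x+\Pi,\ 1/N<\rho<2/N\}.$$
We claim that $\nu(E_x)\lesssim|\Pi|$ whenever $\|\nu\|_{W^1}\le1$.

Let $\zeta\in E_x$ and $(y,\omega)\in B_\zeta$. Write $A_jx=X(\theta,\eta)$ and $A_jy=(Z,\Lambda)$. Apply (18) to the summand $2\psi_j/N$, and use the translation bound for $\phi_K$. This shows that the second difference of $\phi_K$ at $X(\theta,\eta)$, with step $e^{i\gamma}(Z,\Lambda)$, is $O(1)$ for every real $\gamma$.

Every $a=e^{i\theta}(\xi+i\eta)$ with $|\xi|\le K$ realizes the maximum defining $\phi_K$ at $X(\theta,\eta)$. Hence the polynomial $\xi\mapsto2\bar a\cdot Z+\Lambda\,\bar a\cdot\bar a$ has oscillation $O(1)$ on $|\xi|\le K$. Its quadratic coefficients give $|\Lambda|\lesssim K^{-2}$, and its linear coefficients then give $|Z|\lesssim K^{-1}$. That is, $y\in C\Pi$.

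So $E_x^*\subset\{x'\in x+C\Pi,\ \rho\approx1/N\}$, a set of volume $O(|\Pi|/N)$. The claim follows from (4).

Now let $\bar\partial u=f_j$. By (17) and (22),
$$F(x)\lesssim N^{1+s}|\Pi|^{-1}\int_{E_x}\delta^s|u|\,dV.$$
For $\alpha=1$, the claim and (21) give $\|\delta^s|u|\|_{W^1}\gtrsim N^{-1-s}rK^{k/2}$.

For $\alpha=1-1/p$ with $p>p_n$, suppose that $\delta^s|u|\,dV\le\mu_0^{1-\alpha}\mu_1^\alpha$ with $\|\mu_1\|_{W^1}=1$. Hölder's inequality and the claim give $F(x)^p\lesssim N^{p(1+s)}\mu_0(E_x)/|\Pi|$. Applying (23) to the projection of $N^{p(1+s)}\mu_0$ to $\mathbb C^{n-1}$, we obtain
$$\|\delta^s|u|\|_{W^\alpha}\gtrsim N^{-1-s}M_j^{1/p}.$$
In both cases, comparison with (20) shows that (I) fails as $j\to\infty$.

### 6.4 Dimension two

Let $\Phi\ge0$ be smooth, radial and convex on $\mathbb C$, vanishing exactly on the closed unit disc. Let $\rho=1-|w|^2-\Phi(z)$ and $D=\{\rho>0\}$. Put
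$$b(z)=\sum_{j=1}^Jz^{2^j},\qquad f=w^N\overline{b'(z)}\,d\bar z.$$
On the unit disc, $(1-|z|)|b'(z)|$ is bounded independently of $J$.

By (18), $|z|+|d\bar z|_{(z,w)}\le1+o(1)$ uniformly as $|w|\to1$. So, if $N$ is large depending on $J$, then $|f|_*\lesssim|w|^{N/2}\le e^{-N\rho/4}$. Hence $\|\delta^s|f|_*\|_{W^1}\lesssim N^{-1-s}$, with a constant independent of $J$.

Suppose that (I) holds with $\alpha=1$, and let $u$ be the corresponding solution. Its coefficient $u_N$ equals $\bar b$ plus a holomorphic function on the unit disc, so it is harmonic. Fix $|z|=r<1$ and let
$$E=\{(z',w):|z'-z|<(1-r)/2,\ 1/N<\rho<2/N\}.$$
For large $N$ we have $E^*\subset\{|z'-z|<1-r,\ \rho\approx1/N\}$. The mean value property and (4) give
$$N^{-1-s}(1-r)^2|u_N(z)|\lesssim\int_E\delta^s|u|\,dV\lesssim N^{-1-s}(1-r)^2.$$
Thus $|u_N|\le C$ on $|z|=r$, with $C$ independent of $r$ and $J$. Parseval's identity gives $\sum_{j\le J}r^{2^{j+1}}\le C^2$. This is false for $J>C^2$ and $r$ near $1$. ∎
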